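\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\depth}{\mathrm{depth}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{mydef}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{\sffamily\bfseries On class groups of prime discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are infinitely many cubic fields of prime discriminant, of either signature. In particular, $\Q(\sqrt{p})$ and $\Q(\zeta_p + \zeta_p^{-1})$ have class number greater than $1$ for infinitely many primes $p$. We also show that every odd integer divides the class number of $\Q(\sqrt{-p})$ for infinitely many primes $p$, and that for infinitely many primes $p \equiv 5 \bmod 8$ the Pell equations $x^2 - py^2 = \pm 4$ have no odd solution. The primes are found by counting modulo $2$, using Hecke operators in the real case and a new parity law for Hurwitz class numbers in the imaginary case.
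\end{abstract}

\section{Introduction}
Gauss showed in the \emph{Disquisitiones} that the narrow class number of a quadratic field is odd exactly when a single prime ramifies. For these fields genus theory produces no ideal classes at all. The tables show that their class groups are nevertheless often non-trivial. Writing $h(D)$ for the class number of discriminant $D$, we have
\[
h(-23) = 3, \quad h(-47) = 5, \quad h(-71) = 7, \quad h(229) = 3, \quad h(401) = 5.
\]
The heuristics of Cohen and Lenstra \cite{CL} predict that a given odd integer divides $h(-p)$, and also $h(p)$, for a positive proportion of the relevant primes $p$.

In this paper we ask whether such a divisibility happens infinitely often. The first case is divisibility by $3$. By class field theory, it is equivalent to the existence of a cubic field of discriminant $-p$, respectively $p$.

For composite discriminants much is known. Nagell \cite{Nagell} and Ankeny--Chowla \cite{AC} proved that every integer $n$ divides the class number of infinitely many imaginary quadratic fields, and Yamamoto \cite{Yamamoto} did the same for real fields. Davenport and Heilbronn \cite{DH} counted cubic fields asymptotically. The constructions use discriminants of the shape $t^2 - 4y^n$, and these form sets that are too thin for the known methods of detecting primes. Ankeny, Chowla and Hasse \cite{ACH} showed that $\Q(\zeta_p + \zeta_p^{-1})$ has class number greater than $1$ for the primes $p$ in certain quadratic sequences, none of which is known to contain infinitely many primes.

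Analytic methods have reached discriminants with few prime factors. Belabas and Fouvry \cite{BF} found infinitely many cubic fields whose discriminant is squarefree with at most seven prime factors, and Taniguchi and Thorne \cite{TT} lowered this to three. Results on Goldbach's problem give imaginary quadratic fields with two ramified primes and an ideal class of any prescribed even order, see Byeon--Lee \cite{BL} and Dominguez--Miller--Wong \cite{DMW}. For a single prime, the results that we are aware of are conditional. They assume Schinzel's hypothesis (Plans \cite{Plans}), the existence of exceptional characters (Friedlander--Iwaniec \cite{FI}) or a conjecture on Hecke eigenvalues along binary cubic forms (Merikoski \cite{Merikoski}).

The same difficulty is met in the study of $2$-parts. The work of Smith \cite{Smith}, and the proof of Stevenhagen's conjecture on the negative Pell equation by Koymans and Pagano \cite{KP}, draw on the many prime divisors of a typical discriminant. Koymans and Pagano single out discriminants with a fixed number of prime divisors as a case beyond their method. Our results concern the extreme case of one prime divisor, and they are unconditional.

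\begin{theorem}
\label{tCubic}
There are infinitely many totally real cubic fields, and infinitely many complex cubic fields, whose discriminant is a prime number up to sign. If $N(X)$ counts the totally real ones of discriminant at most $X$, then
\[
\limsup_{X \rightarrow \infty} \frac{\log N(X)}{\log X} \geq \frac{1}{3}.
\]
\end{theorem}

For imaginary quadratic fields we can replace $3$ by any odd integer, and we can name the ideal class.

\begin{theorem}
\label{tOrder}
Let $n$ be an odd positive integer. Then there is a prime $p \equiv 7 \bmod 8$ with $p < 2^{n + 2}$ such that the prime ideals above $2$ have order exactly $n$ in the class group of $\Q(\sqrt{-p})$.
\end{theorem}

Our third result is about Pell's equation. Eisenstein asked for which $d \equiv 5 \bmod 8$ the equation $x^2 - dy^2 = 4$ has a solution in odd integers. Stevenhagen \cite{Stevenhagen} proved that there is none for infinitely many squarefree $d$; see \cite{BP} for recent work. We show that $d$ may be taken prime.

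\begin{theorem}
\label{tEisenstein}
There are infinitely many primes $p \equiv 5 \bmod 8$ for which neither of the equations $x^2 - py^2 = \pm 4$ is soluble in odd integers.
\end{theorem}

Theorems \ref{tCubic} and \ref{tOrder} have the following consequences.

\begin{corollary}
\label{cMain}
Let $n \geq 3$ be odd.
\begin{enumerate}
\item[(a)] For infinitely many primes $p$, the class numbers of $\Q(\sqrt{p})$ and $\Q(\zeta_p + \zeta_p^{-1})$ are divisible by $3$.
\item[(b)] For infinitely many primes $p \equiv 7 \bmod 8$, the class groups of $\Q(\sqrt{-p})$ and $\Q(\zeta_p)$ contain an element of order $n$.
\item[(c)] Let $G$ be the dihedral group of order $2n$, or let $G = S_4$. Then there are infinitely many tame $G$-extensions of $\Q$ in which only one finite prime ramifies.
\end{enumerate}
\end{corollary}

Part $(c)$ solves the minimal ramification problem for these dihedral groups in the form considered by Plans \cite{Plans}, who counts finite primes and obtained the answer under Schinzel's hypothesis. If the infinite place is counted as well, as in the conjecture of Boston and Markin \cite{BM}, then Theorem \ref{tCubic} gives infinitely many minimally ramified $S_3$-extensions.

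Let us describe the method. Genus theory makes the class number of every composite fundamental discriminant even. A sum of class numbers, read modulo $2$, therefore sees only prime discriminants. A field does not change when its discriminant is multiplied by a square, so it is enough to solve
\begin{align}
\label{eBasic}
m - ct^2 = p \cdot u^2
\end{align}
with $p$ prime and with $m$ a suitable multiple of a perfect power. For fixed $m$ and $c > 0$ there are finitely many $t$, and the parity of the number of solutions can be computed. That divisor sum identities produce primes in this way was already known to Bouniakowsky and Liouville, see \cite{Dickson}. The use of class number relations modulo a prime goes back to Hartung \cite{Hartung}.

The main obstacle is that parity can be explained by trivial solutions. If $(t + u\sqrt{-p})/2$ has norm $2^n$, then it may just be the $n$-th power of an element of norm $2$, and then it says nothing about the class group. Indeed, the class numbers attached to the non-trivial solutions always have an even sum when $n > 1$ is odd.

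We get around this by remembering the $2$-adic position of each solution. This replaces a single parity by a power series in $\FF_2[[T]]$. Theorem \ref{tParity} shows that the series attached to norm $2^e$ has order of vanishing exactly $e$. The series coming from different divisors of $n$ thus cannot cancel, and a non-trivial solution must exist. The proof of Theorem \ref{tParity} passes through Kloosterman sums. It borrows the splitting function from the theory of $T$-adic exponential sums of Liu--Wan \cite{LiuWan} and Davis--Wan--Xiao \cite{DWX}.

In the real case we take $m$ to be essentially the cube of an auxiliary prime $\ell$. The number of non-trivial solutions of equation (\ref{eBasic}) is then congruent modulo $2$ to a sum of coefficients of cusp forms of weight $72$. By a principle of Serre \cite{Serre}, its parity depends only on the Frobenius class of $\ell$ in a fixed number field. One numerical example therefore yields infinitely many.

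Counting modulo $2$ proves existence and gives no densities. In particular, we do not solve any of the following problems:
\begin{itemize}
\item show that $3$ divides $h(p)$ or $h(-p)$ for a positive proportion of the primes;
\item show that $h(p)$ is unbounded;
\item find infinitely many $S_n$-fields of prime discriminant for some degree $n \geq 4$;
\item remove the square from equation (\ref{eBasic}), as would be needed for elliptic curves of prime conductor;
\item prove Stevenhagen's conjecture on the negative Pell equation for a fixed number of prime divisors.
\end{itemize}

\subsection{Notation and conventions}
\begin{itemize}
\item The letters $p$ and $\ell$ denote primes, and $v_p$ is the $p$-adic valuation.
\item We write $s(m)$ for the sum of the binary digits of an integer $m \geq 0$, and $\mathrm{rad}(n)$ for the product of the primes dividing $n$.
\item If $O$ is a quadratic order of discriminant $D$, then $h(O) = h(D) = |\Pic(O)|$.
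\item For positive $m \equiv 7 \bmod 8$, the Hurwitz class number is $H(m) = \sum_{f^2 \mid m} h(-m/f^2)$.
\item We put $U := 1 + 4\Z_2$, and $\FF_2[U]$ is the space of finite formal sums $\sum c_a [a]$ with $a \in U$ and $c_a \in \FF_2$. A map $\varphi: U \rightarrow U$ acts linearly on it by $\varphi_\ast [a] = [\varphi(a)]$.
\item For $k \geq 1$ we let $\psi_k: U \rightarrow U$ be the map $a \mapsto a^k$.
\item Cubic fields are counted up to isomorphism.
\end{itemize}

\section{Preliminaries}
This section collects the classical facts that we need about cubic fields, quadratic orders and modular forms.

\subsection{Cubic fields}
The following result is due to Hasse \cite{Hasse}.

\begin{prop}
\label{pHasse}
Let $K$ be a non-cyclic cubic field, and let $k$ be the quadratic subfield of its Galois closure $\widetilde{K}$. Then the conductor of the cyclic extension $\widetilde{K}/k$ is generated by a positive integer $\mathfrak{f}$, and $\mathrm{Disc}(K) = \mathfrak{f}^2 \cdot \mathrm{Disc}(k)$. The primes dividing $\mathfrak{f}$ are those that are totally ramified in $K$, and such a prime other than $3$ divides $\mathfrak{f}$ only once. Conversely, every unramified cyclic cubic extension of a quadratic field $k$ is the Galois closure of a cubic field of discriminant $\mathrm{Disc}(k)$.
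\end{prop}

\begin{lemma}
\label{lTotal}
Let $K$ be generated by a root of an irreducible polynomial $x^3 - Ax + B \in \Z[x]$ with $3 \nmid A$. Then every prime that is totally ramified in $K$ divides both $A$ and $B$.
\end{lemma}

\begin{proof}
Modulo such a prime $r$, the polynomial equals $(x - c)^3$ for some integer $c$. Hence $3c \equiv 0$ and $3c^2 \equiv -A$ modulo $r$. The second congruence excludes $r = 3$, and then the first gives $c \equiv 0 \bmod r$.
\end{proof}

\subsection{Quadratic orders}
Let $\OO$ be the set of subrings of $\Z_2$ that are imaginary quadratic orders of odd discriminant. The discriminant identifies $\OO$ with the set of negative integers that are $1$ modulo $8$. Take $O \in \OO$ and put $\pp := O \cap 2\Z_2$. Then $O^\ast = \{\pm 1\}$ and $2O = \pp \bar{\pp}$, where $\pp$ and $\bar{\pp}$ are distinct invertible prime ideals of norm $2$.

\begin{mydef}
We write $d(O)$ for the order of $\bar{\pp}$ in $\Pic(O)$. The two generators of $\bar{\pp}^{d(O)}$ are units of $\Z_2$, and we write $\alpha(O)$ for the one that lies in $U$.

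For $e \geq 1$, we let $R_e$ be the set of $a \in U$ that satisfy $a^2 - ta + 2^e = 0$ for some odd integer $t = t(a)$ with $t^2 < 2^{e + 2}$.
\end{mydef}

For odd $t$, the polynomial $x^2 - tx + 2^e$ has exactly one root $a \in \Z_2^\ast$, and $t = a + 2^e/a$. So for $e \geq 2$ the map $a \mapsto t(a)$ is a bijection from $R_e$ to the set of integers $t \equiv 1 \bmod 4$ with $t^2 < 2^{e + 2}$.

\begin{lemma}
\label{lOrders}
Let $O \in \OO$ and $e \geq 1$. If $d(O) \mid e$, then $O \cap R_e = \{\alpha(O)^{e/d(O)}\}$. Otherwise $O \cap R_e$ is empty.
\end{lemma}

\begin{proof}
An element $a \in O \cap R_e$ has norm $2^e$ and does not lie in $\pp$. Hence $aO = \bar{\pp}^e$, which forces $d(O) \mid e$ and $a = \pm \alpha(O)^{e/d(O)}$. The sign is $+$ because $a \in U$.

Conversely, suppose that $d(O) \mid e$ and put $a := \alpha(O)^{e/d(O)}$. Then $a$ has norm $2^e$, and its trace $t$ is odd since $\bar{a} \in \pp$. In particular $a$ is not rational, so $t^2 < 2^{e + 2}$.
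\end{proof}

We define two families of elements of $\FF_2[U]$ by
\[
B_e := \sum_{a \in R_e} H(2^{e + 2} - t(a)^2) \cdot [a], \qquad P_n := \sum_{\substack{O \in \OO \\ d(O) = n}} h(O) \cdot [\alpha(O)].
\]
The members of $\OO$ that contain a given $a \in R_e$ are the orders of $\Q(a)$ containing $\Z[a]$. Their class numbers add up to $H(2^{e + 2} - t(a)^2)$. Lemma \ref{lOrders} now shows that the sum defining $P_n$ is finite and that
\begin{align}
\label{eBP}
B_e = \sum_{n \mid e} (\psi_{e/n})_\ast P_n.
\end{align}

\subsection{Hecke operators modulo $2$}
The next proposition is an instance of Serre's principle \cite{Serre}. We include the proof.

\begin{prop}
\label{pFrob}
Let $N$ and $c$ be positive integers with no prime divisor greater than $3$. Let $f = \sum_m a(m) q^m$ be a cusp form of even weight on $\Gamma_0(N)$ with integer coefficients. Then there is a finite Galois extension $M/\Q$, unramified at all primes greater than $3$, with the following property. For primes $\ell > 3$, the parities of $a(c\ell)$ and $a(c\ell^3)$ depend only on the Frobenius class of $\ell$ in $\Gal(M/\Q)$.
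\end{prop}

\begin{proof}
By the theory of newforms we can write $f = \sum_i \gamma_i f_i$, where $f_i(z) = g_i(d_iz)$ for a normalized newform $g_i$ of level dividing $N/d_i$. There is a number field $L$ that contains the $\gamma_i$ and whose ring of integers contains the coefficients of the $g_i$. For $\ell > 3$ we have $T_\ell f_i = \lambda_i(\ell) f_i$.

Fix a prime $\mathfrak{l}$ of $L$ above $2$. By Deligne \cite{Deligne}, there are continuous two-dimensional representations $\rho_i$ of $\Gal(\overline{\Q}/\Q)$ over the valuation ring of $L_{\mathfrak{l}}$, unramified at all $\ell > 3$, such that $\rho_i(\mathrm{Frob}_\ell)$ has trace $\lambda_i(\ell)$. Choose $r \geq 1$ such that $r + v_{\mathfrak{l}}(\gamma_i) \geq 1$ for all $i$. Let $M$ be the compositum of the fields cut out by the $\rho_i$ modulo $\mathfrak{l}^r$. If $\ell$ and $\ell'$ have the same Frobenius class in $\Gal(M/\Q)$, then for all $j \geq 1$
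\[
T_\ell^j f - T_{\ell'}^j f = \sum_i \gamma_i \left(\lambda_i(\ell)^j - \lambda_i(\ell')^j\right) f_i \equiv 0 \bmod \mathfrak{l}.
\]
The left-hand side has integer coefficients, so it vanishes modulo $2$.

Modulo $2$, the $m$-th coefficient of $T_\ell f$ is $a(m\ell) + a(m/\ell)$, where the last term is omitted if $\ell \nmid m$. It follows that the $c$-th coefficients of $T_\ell f$ and $T_\ell^3 f$ are congruent to $a(c\ell)$ and $a(c\ell^3)$ respectively.
\end{proof}

\section{A parity law for Hurwitz class numbers}
\subsection{Statement of the parity law}
We measure the amount of cancellation in a formal sum as follows.

\begin{mydef}
The depth of $A = \sum c_a [a] \in \FF_2[U]$ is the $T$-adic valuation of
\[
\sum_a c_a \cdot (1 + T)^{(a - 1)/4} \in \FF_2[[T]].
\]
\end{mydef}

Thus $A$ has positive depth exactly when $\sum c_a = 0$, and $0$ has infinite depth. If finitely many elements have pairwise different depths, then the depth of their sum is the least of these.

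\begin{theorem}
\label{tParity}
We have $\depth(B_e + [1]) = e$ for all odd $e \geq 1$.
\end{theorem}

The proof uses a change of coordinates on $U$, which the next lemma permits. By an isometry we mean a distance preserving map $U \rightarrow U$. Such a map is bijective, since $U$ is compact.

\begin{lemma}
\label{lIsometry}
If $\varphi$ is an isometry, then $\depth(\varphi_\ast A) = \depth(A)$ for all $A \in \FF_2[U]$.
\end{lemma}

\begin{proof}
Identify $U$ with $\Z_2$ by $a \mapsto \kappa = (a - 1)/4$, and let $\kappa_0, \kappa_1, \dots$ be the binary digits of $\kappa$. Let $V_i$ be the space of functions $\Z_2 \rightarrow \FF_2$ spanned by $\binom{\kappa}{0}, \dots, \binom{\kappa}{i}$. Then $\depth(A) > i$ if and only if $A$ annihilates $V_i$.

By Lucas' theorem, $V_i$ is spanned by the monomials $\prod_{j \in S} \kappa_j$ with $\sum_{j \in S} 2^j \leq i$. Since $\kappa_j^2 = \kappa_j$, we get $V_i \cdot V_{i'} \subseteq V_{i + i'}$. We also see that $V_{2^j - 1}$ contains every function of $\kappa_0, \dots, \kappa_{j - 1}$.

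Because $\varphi$ is an isometry, the $j$-th digit of $\varphi(\kappa)$ is $\kappa_j$ plus a function of $\kappa_0, \dots, \kappa_{j - 1}$. So this digit lies in $V_{2^j}$, and therefore composition with $\varphi$ maps each $V_i$ into itself. The same holds for $\varphi^{-1}$, and the lemma follows.
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem \ref{tParity}}{Proof of the parity law}}
The set $R_1$ consists of the unit root $a$ of $x^2 + x + 2$, and $a \equiv 5 \bmod 8$. Since $H(7) = 1$ and $(a - 1)/4$ is odd, the element $B_1 + [1] = [a] + [1]$ has depth $1$. For the rest of this section $e \geq 3$ is odd and $q := 2^e$.

\subsubsection*{Kloosterman sums}
For $x \in \FF_q^\ast$ define
\[
\Kl(x) := \sum_{z \in \FF_q^\ast} (-1)^{\Tr(z + x/z)},
\]
where $\Tr$ is the trace to $\FF_2$. We use the theorem of Lachaud and Wolfmann \cite{LW}: the values of $-\Kl$ are the integers $t \equiv 1 \bmod 4$ with $t^2 < 4q$, and each such $t$ is taken exactly $H(4q - t^2)$ times. This comes from Deuring's count of elliptic curves, since the curve $Y^2 + XY = X^3 + x$ has $q + 1 + \Kl(x)$ points over $\FF_q$.

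Let $\omega: \FF_q \rightarrow \Z_2[\zeta_{q - 1}]$ be the Teichm\"uller lift, with $\omega(0) = 0$. For $j$ modulo $q - 1$, consider the Gauss sum
\[
g(j) := \sum_{z \in \FF_q^\ast} \omega(z)^{-j} (-1)^{\Tr(z)}.
\]
The substitution $z \mapsto z^2$ shows that $g(2j) = g(j)$. So $g(j)$ is fixed by Frobenius and lies in $\Z_2$. Stickelberger's theorem \cite[Section 6.2]{Washington} states that $v_2(g(j)) = s(j)$ for $1 \leq j \leq q - 2$. For these $j$ we put $b_j := g(j)^2/4$, so that
\begin{align}
\label{eStick}
b_j \in \Z_2, \qquad v_2(b_j) = 2s(j) - 2.
\end{align}
We have $\sum_{x \neq 0} \Kl(x) \omega(x)^{-j} = g(j)^2$ and $g(0) = -1$. Hence Fourier inversion on $\FF_q^\ast$ gives for $x \neq 0$
\begin{align}
\label{eFourier}
(q - 1) \Kl(x) = 1 + 4k(x), \qquad \text{where } k(x) := \sum_{j = 1}^{q - 2} b_j \omega(x)^j.
\end{align}
Note that $k$ is a function from $\FF_q$ to $\Z_2$ with $k(0) = 0$.

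The map $\varphi(a) := (1 - q)(a + q/a)$ is an isometry of $U$, and it sends $a \in R_e$ to $(1 - q)t(a)$. By the theorem of Lachaud and Wolfmann and equation (\ref{eFourier}), we obtain
\[
\varphi_\ast(B_e + [1]) = [1 - q^2] + \sum_{x \in \FF_q^\ast} [1 + 4k(x)].
\]
The first term contributes the power series $(1 + T)^{-q^2/4}$. In $\FF_2[[T]]$ this is congruent to $1 = (1 + T)^{k(0)}$ modulo $T^{q^2/4}$, and $q^2/4 > e$. In view of Lemma \ref{lIsometry}, it remains to prove that
\begin{align}
\label{eGoal}
\sum_{x \in \FF_q} (1 + T)^{k(x)} \equiv T^e \bmod (2, T^{e + 1}).
\end{align}

\subsubsection*{A product formula}
Let
\[
E(X) := \exp\left(\sum_{m \geq 0} \frac{X^{2^m}}{2^m}\right) \in 1 + X + X^2 \Z_2[[X]]
\]
be the Artin--Hasse series. Define $\pi \in T + T^2 \Z_2[[T]]$ by $E(\pi) = 1 + T$. For $z$ in the image of $\omega$ put $\tau(z) := \sum_{i = 0}^{e - 1} z^{2^i} \in \Z_2$. Then $\tau(z^2) = \tau(z)$, and taking logarithms shows that
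\[
\prod_{i = 0}^{e - 1} E(\pi z^{2^i}) = (1 + T)^{\tau(z)}.
\]
Doubling modulo $q - 1$ permutes the indices $1, \dots, q - 2$ and preserves $b_j$. We deduce that
\[
\left(\prod_{j = 1}^{q - 2} E(\pi \omega(x)^j)^{b_j}\right)^e = \prod_{j = 1}^{q - 2} (1 + T)^{b_j \tau(\omega(x)^j)} = (1 + T)^{e \cdot k(x)}.
\]
Raise both sides to the power $1/e \in \Z_2$ and reduce modulo $2$. This yields the identity
\begin{align}
\label{eProduct}
(1 + T)^{k(x)} = \prod_{j = 1}^{q - 2} E(\pi x^j)^{b_j} \quad \text{in } \FF_q[[\pi]] = \FF_q[[T]].
\end{align}

\subsubsection*{End of proof}
By equation (\ref{eStick}), the reduction of $E(X)^{b_j}$ modulo $2$ is a power series in $X^{4^{s(j) - 1}}$ with constant term $1$. If $s(j) = 1$, then it begins with $1 + X$. Expanding equation (\ref{eProduct}), we get a sum of terms $c \cdot \pi^i x^m$ indexed by tuples $(n_j)_j$ of non-negative integers. Here $c \in \FF_2$ does not depend on $x$, and
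\[
i = \sum_j n_j 4^{s(j) - 1}, \qquad m = \sum_j n_j 4^{s(j) - 1} j.
\]
The function $s$ is subadditive and invariant under doubling. Therefore
\begin{align}
\label{eDigits}
s(m) \leq \sum_j s(n_j) s(j) \leq \sum_j n_j s(j) \leq i.
\end{align}
The second inequality is strict unless all $n_j$ are at most $1$. The third is strict unless $n_j = 0$ whenever $s(j) \geq 2$.

Now $\sum_{x \in \FF_q} x^m$ equals $1$ if $m$ is a positive multiple of $q - 1$, and it vanishes otherwise. Every positive multiple of $2^e - 1$ has digit sum at least $e$. So the terms with $i < e$ disappear after summing over $x$.

A term with $i = e$ can survive only if equality holds throughout (\ref{eDigits}). Then $n_j = 1$ for each of the $e$ indices $j = 1, 2, 4, \dots, 2^{e - 1}$, and $n_j = 0$ for all other $j$. This term is $\pi^e x^{q - 1}$, and it contributes $\pi^e$. We have established equation (\ref{eGoal}), and with it Theorem \ref{tParity}. \qed

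\section{\texorpdfstring{Proof of Theorem \ref{tOrder}}{Proof of Theorem 1.2}}
We first remove the trivial solutions by M\"obius inversion.

\begin{prop}
\label{pTwo}
Let $n > 1$ be odd. Then $\depth(P_n) = n/\mathrm{rad}(n)$. In particular, there are at least two orders $O \in \OO$ such that $d(O) = n$ and $h(O)$ is odd.
\end{prop}

\begin{proof}
We have $\psi_k \circ \psi_{k'} = \psi_{kk'}$, $\psi_k(1) = 1$ and $\sum_{e \mid n} \mu(n/e) = 0$. So equation (\ref{eBP}) inverts to
\[
P_n = \sum_{e \mid n} \mu(n/e) \cdot (\psi_{n/e})_\ast (B_e + [1]).
\]
For odd $k$ the map $\psi_k$ is an isometry. By Theorem \ref{tParity} and Lemma \ref{lIsometry}, the term indexed by $e$ has depth $e$ whenever $n/e$ is squarefree. These depths are distinct, and the least of them is $n/\mathrm{rad}(n)$.

Since the depth of $P_n$ is finite, some order with $d(O) = n$ has odd class number. Since the depth is positive, the number of such orders is even.
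\end{proof}

Let $O$ be one of these orders. An order of odd discriminant $D < 0$ has $2^{r - 1}$ ideal classes of order at most $2$, where $r$ is the number of primes dividing $D$, see \cite[Proposition 3.11]{Cox}. As $D \equiv 1 \bmod 8$, we conclude that $O$ has discriminant $-p^{2j + 1}$ for a prime $p \equiv 7 \bmod 8$ and some $j \geq 0$. Furthermore $O$ contains an element of $R_n$, so $p < 2^{n + 2}$.

Write $O_{\max}$ for the ring of integers of $\Q(\sqrt{-p})$. We call $O$ \emph{exceptional} if $d(O_{\max}) \neq n$.

\begin{lemma}
\label{lExceptional}
For given $n$, at most one of the orders in Proposition \ref{pTwo} is exceptional.
\end{lemma}

\begin{proof}
Let $O$ be exceptional, of conductor $p^j$, and put $d := d(O_{\max})$. The natural map $\Pic(O) \rightarrow \Pic(O_{\max})$ has a kernel of order $p^j$, see \cite[Theorem 7.24]{Cox}. Hence $n = p^i d$ with $i \geq 1$. Dirichlet's class number formula gives $d \leq h(-p) < p$. So $p$ is the largest prime divisor of $n$, and $n$ determines both $p$ and $i$.

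It remains to determine $j$. Put
\[
\beta := \alpha(O_{\max})^{p^{i - 1}} = \frac{t + u\sqrt{-p}}{2}
\]
with $t, u \in \Z$. Then $u \neq 0$, and $p \nmid t$ because the norm of $\beta$ is a power of $2$. Lemma \ref{lOrders} and $d(O) = n$ imply that $\beta \notin O$ and $\beta^p \in O$. The coefficient of $\sqrt{-p}$ in $(2\beta)^p$ is
\[
\sum_{r \text{ odd}} \binom{p}{r} t^{p - r} u^r (-p)^{(r - 1)/2}.
\]
The term with $r = 1$ has valuation $v_p(u) + 1$. All other terms have larger valuation, since $p \geq 7$. Thus $v_p(u) < j \leq v_p(u) + 1$, which determines $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tOrder}]
For $n = 1$ take $p = 7$. For $n > 1$, Proposition \ref{pTwo} and Lemma \ref{lExceptional} provide an order that is not exceptional. The corresponding prime $p$ has the required properties.
\end{proof}

\begin{remark}
Exceptional orders do occur. For $n = 7$, the orders in Proposition \ref{pTwo} have discriminant $-71$, $-151$, $-223$, $-431$, $-463$, $-487$, $-503$ and $-7^3$.
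\end{remark}

\section{Two families of cubic polynomials}
We now turn to real fields. Let $\mathcal{W}$ be the set of integers $p^{4j + 1} u^2$, where $p \equiv 5 \bmod 8$ is prime, $j \geq 0$ and $u$ is coprime to $2p$. We refer to $p$ as the prime \emph{attached} to such an integer. Observe that
\begin{align}
\label{eSquares}
m \in \mathcal{W} \Longleftrightarrow mv^2 \in \mathcal{W} \qquad \text{if } \gcd(v, 2m) = 1.
\end{align}
Let $\Delta(z) = q \prod_{m \geq 1} (1 - q^m)^{24}$, where now $q = e^{2\pi i z}$. For $c \geq 1$, define integers $a_c(m)$ by
\[
\Delta(z)^5 \Delta(cz) = \sum_{m \geq 1} a_c(m) q^m.
\]
This is a cusp form of weight $72$ on $\Gamma_0(c)$.

\begin{lemma}
\label{lDelta}
Modulo $2$, the integer $a_c(m)$ is the number of odd $k > 0$ with $m - ck^2 \in \mathcal{W}$.
\end{lemma}

\begin{proof}
Jacobi's identity for $\prod (1 - q^m)^3$ gives the well-known congruence
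\[
\Delta(z) \equiv \sum_{k > 0 \text{ odd}} q^{k^2} \bmod 2.
\]
It therefore suffices to show that $\Delta^5 \equiv \sum_{m \in \mathcal{W}} q^m$. We have $\Delta(z)^5 \equiv \Delta(z)\Delta(4z)$. So the $m$-th coefficient of $\Delta^5$ has the parity of the number of representations $m = x^2 + 4y^2$ with $x, y$ odd and positive.

There are none unless $m \equiv 5 \bmod 8$. In that case every representation of $m$ as a sum of two squares has this shape, up to signs and order. By the two squares theorem, their number is zero if some prime congruent to $3$ modulo $4$ divides $m$ to an odd power, and otherwise it equals
\[
\frac{1}{2} \prod_{p \equiv 1 \bmod 4} (v_p(m) + 1).
\]
This is odd precisely when exactly one $v_p(m)$ is odd and this exponent is $1$ modulo $4$. Then $p \equiv m \equiv 5 \bmod 8$, so the condition is that $m \in \mathcal{W}$.
\end{proof}

For a prime $\ell > 3$ and an odd integer $k > 0$, we consider the polynomials
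\[
f_{\ell, k} := x^3 - \ell x + 4k, \qquad g_{\ell, k} := x^3 - 2\ell x + 2k.
\]
Their discriminants are $4(\ell^3 - 108k^2)$ and $4(8\ell^3 - 27k^2)$. By Eisenstein's criterion, $g_{\ell, k}$ is irreducible.

\begin{mydef}
Let $I(\ell)$ be the set of odd $k > 0$ such that $\ell \nmid k$, $\ell^3 - 108k^2 \in \mathcal{W}$ and $f_{\ell, k}$ is irreducible. Let $J(\ell)$ be the set of odd $k > 0$ such that $\ell \nmid k$ and $8\ell^3 - 27k^2 \in \mathcal{W}$.
\end{mydef}

\begin{prop}
\label{pFields}
Let $\ell > 3$ be prime.
\begin{enumerate}
\item[(a)] Let $k \in I(\ell)$, and let $p$ be attached to $\ell^3 - 108k^2$. Then $f_{\ell, k}$ defines a totally real cubic field of discriminant $p$.
\item[(b)] Let $k \in J(\ell)$, and let $p$ be attached to $8\ell^3 - 27k^2$. Then every unit of $\Q(\sqrt{p})$ is congruent to $1$ modulo $2$.
\end{enumerate}
In both cases $\left(\frac{-3p}{\ell}\right) = 1$.
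\end{prop}

\begin{proof}
In both cases the polynomial has discriminant $p$ times a non-zero square. So it defines a totally real, non-cyclic cubic field $K$ with quadratic resolvent $\Q(\sqrt{p})$. Modulo $\ell$, the discriminant is $-3$ times a non-zero square, which proves the last claim.

In case $(a)$, no prime is totally ramified in $K$ by Lemma \ref{lTotal}. Hence $K$ has discriminant $p$ by Proposition \ref{pHasse}.

In case $(b)$, the prime $2$ is totally ramified, and by Lemma \ref{lTotal} no other prime is. So $\widetilde{K}/\Q(\sqrt{p})$ is cyclic of degree $3$ and conductor $2$. The prime $2$ is inert in $\Q(\sqrt{p})$. The associated ray class character is non-trivial, and hence injective, on the multiplicative group $\FF_4^\ast$ of the residue field. It is trivial on the image of the global units, so this image is trivial.
\end{proof}

\begin{prop}
\label{pCount}
For every prime $\ell > 3$ we have
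\[
|J(\ell)| \equiv a_{27}(8\ell^3) + a_{27}(8\ell) \bmod 2.
\]
If $\ell \equiv 1 \bmod 8$, then also
\[
|I(\ell)| \equiv a_{108}(\ell^3) + a_{108}(\ell) + a_{12}(\ell) \bmod 2.
\]
\end{prop}

\begin{proof}
We apply Lemma \ref{lDelta} and subtract the unwanted $k$. If $k = \ell k'$, then
\[
8\ell^3 - 27k^2 = \ell^2(8\ell - 27k'^2), \qquad \ell^3 - 108k^2 = \ell^2(\ell - 108k'^2).
\]
When one of these numbers is positive, we have $0 < k' < \ell$, so its second factor is coprime to $\ell$. By equation (\ref{eSquares}), the multiples of $\ell$ contribute $a_{27}(8\ell)$ and $a_{108}(\ell)$ respectively. This proves the first congruence.

Now let $\ell \equiv 1 \bmod 8$, and let $\mathcal{R}$ be the set of odd $k > 0$ such that $\ell \nmid k$, $\ell^3 - 108k^2 \in \mathcal{W}$ and $f_{\ell, k}$ is reducible. We claim that $\mathcal{R}$ is in bijection with the set of odd $b > 0$ satisfying $\ell - 12b^2 \in \mathcal{W}$. The second congruence then follows from Lemma \ref{lDelta}.

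Take $k \in \mathcal{R}$. The discriminant of $f_{\ell, k}$ is not a square, so there is exactly one integer root $r$, and $4k = r(\ell - r^2)$. If $r$ were odd, then $8$ would divide $4k$. So $r$ is even, and then $r = \pm 4b$ with $b > 0$ odd. This gives $k = b \cdot |\ell - 16b^2|$ and
\begin{align}
\label{eFactor}
\ell^3 - 108k^2 = (\ell - 12b^2)(\ell - 48b^2)^2.
\end{align}
Whenever $\ell - 12b^2$ is positive, it is coprime to $3\ell$. It is then also coprime to the odd number $\ell - 48b^2 = 4(\ell - 12b^2) - 3\ell$. Equations (\ref{eSquares}) and (\ref{eFactor}) show that $\ell - 12b^2 \in \mathcal{W}$.

Conversely, let $b > 0$ be odd with $\ell - 12b^2 \in \mathcal{W}$. Then $b < \ell$, so $k := b \cdot |\ell - 16b^2|$ is odd and coprime to $\ell$. One of $\pm 4b$ is a root of $f_{\ell, k}$, and the same two equations show that $k \in \mathcal{R}$. The two constructions are mutually inverse, which proves the claim.
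\end{proof}

\begin{theorem}
\label{tOdd}
There is a finite Galois extension $M/\Q$, containing $\Q(\zeta_{24})$ and unramified at all primes greater than $3$, such that the following holds for primes $\ell > 3$. If $\ell$ has the same Frobenius class in $\Gal(M/\Q)$ as $17$, then $|I(\ell)|$ is odd. If $\ell$ has the same Frobenius class as $5$, then $|J(\ell)|$ is odd.
\end{theorem}

\begin{proof}
Let $M$ be the compositum of $\Q(\zeta_{24})$ and the fields provided by Proposition \ref{pFrob} for the coefficients appearing in Proposition \ref{pCount}. Primes in the class of $17$ are $1$ modulo $8$. So it is enough to check that $|I(17)|$ and $|J(5)|$ are odd.

The positive values of $17^3 - 108k^2$, for $k = 1, 3, 5$, are
\[
4805 = 5 \cdot 31^2, \qquad 3941 = 7 \cdot 563, \qquad 2213.
\]
The second is not in $\mathcal{W}$, and the third is a prime congruent to $5$ modulo $8$. The polynomial $f_{17, 1} = x^3 - 17x + 4$ has the root $4$, while $f_{17, 5} = x^3 - 17x + 20$ has no integer root. Thus $I(17) = \{5\}$.

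The positive values of $8 \cdot 5^3 - 27k^2$ with $5 \nmid k$, for $k = 1, 3$, are $973 = 7 \cdot 139$ and the prime $757 \equiv 5 \bmod 8$. Thus $J(5) = \{3\}$.
\end{proof}

\section{\texorpdfstring{Proof of Theorems \ref{tCubic} and \ref{tEisenstein}}{Proof of Theorems 1.1 and 1.3}}
\subsection{Infinitely many primes}
Let $M$ be as in Theorem \ref{tOdd}. For $\ell_0 \in \{5, 17\}$ and a real number $P$, let $\mathcal{L}(\ell_0, P)$ be the set of primes $\ell > 3$ that have the same Frobenius class in $\Gal(M/\Q)$ as $\ell_0$ and satisfy
\[
\left(\frac{-3p}{\ell}\right) = -1 \quad \text{for all primes } p \leq P \text{ with } p \equiv 5 \bmod 8.
\]
Let $M_P$ be obtained from $M$ by adjoining the square roots of these primes $p$. The field $M$ contains $\sqrt{-3}$ and is unramified at each such $p$, so the conditions above are independent. By the Chebotarev density theorem for $M_P/\Q$, the set $\mathcal{L}(\ell_0, P)$ has positive density.

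\begin{proof}[Proof of Theorem \ref{tEisenstein}]
Given $P$, pick $\ell \in \mathcal{L}(5, P)$. The set $J(\ell)$ is non-empty by Theorem \ref{tOdd}. Proposition \ref{pFields} gives a prime $p \equiv 5 \bmod 8$ such that all units of $\Q(\sqrt{p})$ are $1$ modulo $2$, and hence lie in $\Z[\sqrt{p}]$. A solution of $x^2 - py^2 = \pm 4$ in odd integers would give a unit $(x + y\sqrt{p})/2$ outside this ring. Finally $p > P$, because $\left(\frac{-3p}{\ell}\right) = 1$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{tCubic}]
Given $P$, pick $\ell \in \mathcal{L}(17, P)$. Theorem \ref{tOdd} and Proposition \ref{pFields} give a totally real cubic field of prime discriminant $p \equiv 5 \bmod 8$, and $p > P$ as before.

For complex fields, apply Theorem \ref{tOrder} with $n = 3, 9, 27, \dots$ The resulting primes $p$ are distinct and satisfy $3 \mid h(-p)$. By class field theory and Proposition \ref{pHasse}, each $-p$ is the discriminant of a cubic field.
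\end{proof}

\subsection{Counting the fields}
Let $\mathcal{K}$ be the set of totally real cubic fields $K$ whose discriminant is a prime $p_K \equiv 5 \bmod 8$. For $K \in \mathcal{K}$, let $Q_K$ be the positive definite integral binary quadratic form $\theta \mapsto \Tr_{K/\Q}(\theta^2)/2$ on the lattice $\Lambda_K$ of algebraic integers of trace zero in $K$.

\begin{lemma}
\label{lForm}
The form $Q_K$ has discriminant $-3p_K$. Every $\ell \in \mathcal{L}(17, P)$ is represented by $Q_K$ for some $K \in \mathcal{K}$ with $P < p_K \leq \ell^3$.
\end{lemma}

\begin{proof}
The trace maps the ring of integers of $K$ onto $\Z$, since otherwise $3$ would divide the different. So the orthogonal sum $\Z \oplus \Lambda_K$ has index $3$ in that ring. The trace form then has determinant $9p_K$ on $\Z \oplus \Lambda_K$, and determinant $3p_K$ on $\Lambda_K$. For the second statement, take $k \in I(\ell)$. A root of $f_{\ell, k}$ has trace $0$, and its square has trace $2\ell$.
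\end{proof}

We need two upper bounds for the number $\pi_Q(Y)$ of primes up to $Y$ represented by a primitive, positive definite form $Q$ of discriminant $-D$. The first is the Brun--Titchmarsh inequality of Zaman \cite{Zaman}. It provides absolute constants $c_1, c_2 \geq 1$ such that
\begin{align}
\label{eBT}
\pi_Q(Y) \leq \frac{c_1 Y}{h(-D) \log Y} \qquad \text{for } Y \geq D^{c_2}.
\end{align}
The second is
\begin{align}
\label{eTrivial}
\pi_Q(Y) \ll \frac{Y}{\sqrt{D}} + 1.
\end{align}
Indeed, primes are represented by primitive vectors. If the ellipse $Q \leq Y$ contains two independent lattice vectors, then its number of lattice points is bounded by a constant times its area. If it does not, then it contains at most two primitive vectors.

\begin{proof}[Proof of the second part of Theorem \ref{tCubic}]
Suppose that $N(X) \ll X^{1/3 - \epsilon}$ for some $0 < \epsilon < 1/3$. Write $h_K := h(-3p_K)$. Siegel's theorem gives $h_K \gg p_K^{2/5}$, so $\sum_{K \in \mathcal{K}} 1/h_K$ converges. Choose $P$ with
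\[
\sum_{p_K > P} \frac{1}{h_K} \leq \frac{1}{8}.
\]
Let $\delta > 0$ be the density of $\mathcal{L} := \mathcal{L}(17, P)$, and choose $P' > P$ with
\[
\sum_{p_K > P'} \frac{c_1}{h_K} \leq \frac{\delta}{4}.
\]
We count the primes $\ell \leq Y$ in $\mathcal{L}$ by means of Lemma \ref{lForm}, splitting the fields into three ranges.

First let $P < p_K \leq P'$, and let $L$ be the Hilbert class field of $\Q(\sqrt{-3p_K})$. It has degree $2h_K$ over $\Q$ and contains $\sqrt{-3}$. The field $M_P$ is unramified at $p_K$. Hence $L \cap M_P$ is a solvable, everywhere unramified extension of $\Q(\sqrt{-3})$, and so it equals $\Q(\sqrt{-3})$. It follows that $[LM_P : M_P] = h_K$.

Apart from divisors of $3p_K$, the primes represented by $Q_K$ have their Frobenius in a single conjugacy class of $\Gal(L/\Q)$, and this class has at most two elements \cite[Section 9]{Cox}. By the Chebotarev density theorem, those that lie in $\mathcal{L}$ have density at most $2\delta/h_K$. So the finitely many fields in the first range account for at most $(\delta/4 + o(1)) Y/\log Y$ primes.

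Next, the fields with $P' < p_K \leq Y^{1/c_2}/3$ account for at most $(\delta/4) Y/\log Y$ primes by equation (\ref{eBT}).

Finally, by equation (\ref{eTrivial}) and partial summation, the fields with $Y^{1/c_2}/3 < p_K \leq Y^3$ account for
\[
\ll Y \sum_{p_K > Y^{1/c_2}/3} p_K^{-1/2} + N(Y^3) \ll Y^{1 - 1/(6c_2)} + Y^{1 - 3\epsilon}
\]
primes. In total, $\mathcal{L}$ contains at most $(\delta/2 + o(1)) Y/\log Y$ primes up to $Y$. This contradicts the definition of $\delta$.
\end{proof}

\subsection{\texorpdfstring{Proof of Corollary \ref{cMain}}{Proof of Corollary 1.4}}
Let $K \in \mathcal{K}$ and $p = p_K$. Then $3 \mid h(p)$ by Proposition \ref{pHasse}. The extension $\Q(\zeta_p + \zeta_p^{-1})/\Q(\sqrt{p})$ is totally ramified at $p$, so the norm map on class groups is surjective. Since $\mathcal{K}$ is infinite, this proves $(a)$.

Applying Theorem \ref{tOrder} to the odd multiples of $n$ gives infinitely many primes $p$ such that the class group of $\Q(\sqrt{-p})$ has an element of order $n$. The extension $\Q(\zeta_p)/\Q(\sqrt{-p})$ is totally ramified at $p$, and $(b)$ follows in the same way.

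For these primes, $\Q(\sqrt{-p})$ has an unramified cyclic extension of degree $n$. Complex conjugation acts on the class group by inversion. So this extension is dihedral of degree $2n$ over $\Q$, and $p$ is its only ramified finite prime, with ramification index $2$.

It remains to treat $S_4$. Let $K \in \mathcal{K}$ and write $(p) = \pp_1 \pp_2^2$ in $K$, where $p = p_K$. The narrow ray class group modulo $\pp_1 \pp_2$ contains the quotient of $\FF_p^\ast \times \FF_p^\ast \times \{\pm 1\}^3$ by the image of the units of $K$. The unit group has three generators, so this quotient has $2$-rank at least $2$.

Hence the classes $\beta \in K^\ast/K^{\ast 2}$ for which $K(\sqrt{\beta})/\Q$ is unramified outside $p$ and $\infty$ form a group of order at least $4$. The square root of $N_{K/\Q}(\beta)$ lies in the Galois closure of $K(\sqrt{\beta})$, so this norm is $1$ or $p$ modulo squares. Therefore some non-trivial $\beta$ in the group has square norm. Since $K$ is not cyclic, the Galois closure of $K(\sqrt{\beta})$ then has group $S_4$, see \cite{Heilbronn}. Its only ramified finite prime is $p$, which does not divide $24$. This proves $(c)$. \qed

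\end{document}
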